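\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\parskip=\smallskipamount

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introthm}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ot}{\otimes}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}

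\begin{document}

\title[Khovanov spectra and immersed surface cobordisms]
{Khovanov Spectra, Immersed Surface Cobordisms and the Sweep-Around Move}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the maps which surfaces with double points induce on Khovanov homology to the
Khovanov spectrum, and prove that the lifts are invariant up to sign under isotopy in
$\RR^3\times I$. Under isotopy in $S^3\times I$ they are invariant up to sign modulo the Hopf
map $\eta$. This error term does occur: the Khovanov spectrum of the trefoil violates the
sweep-around move.
\end{abstract}

\maketitle

\section{Introduction}

A cobordism between links in $\RR^3$ induces a map on Khovanov homology \cite{Kh1}, and up to
sign this map depends only on the isotopy class of the cobordism \cite{J,Kh2,BN}. We are
concerned with three later extensions of this theorem. S.~Morrison, K.~Walker and P.~Wedrich
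allowed the isotopies to take place in $S^3\times I$, by verifying a non-local relation
called the sweep-around move \cite{MWW}. T.~Lawson, R.~Lipshitz and S.~Sarkar \cite{LLS2}
lifted the maps of embedded surfaces in $\RR^3\times I$ to the Khovanov spectrum $\X(L)$ of
\cite{LS,HKK}. S.~Carter, B.~Cooper, M.~Khovanov and V.~Krushkal allowed the surfaces to have
transverse double points \cite{CCKK}.

The sweep-around move is the basis of the skein lasagna invariants of $4$-manifolds, and it
gives a second approach to double points \cite{RSWWZ}. It is pointed out in
\cite[\S 3.2]{CCKK} that this move was not known to hold for $\X$, and that movie moves
offer a possible way to extend $\X$ to immersed surfaces.

The aim of this paper is to find out how far the three extensions can be combined. The answer
involves the Hopf map $\eta\in\pi_1\Sph\cong\ZZ/2$. Informally it reads as follows.

\begin{introthm}
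The Khovanov spectrum is functorial, up to sign, for surfaces with double points in
$\RR^3\times I$. In $S^3\times I$ it is not functorial, even for embedded surfaces, but it is
functorial modulo $\eta$.
\end{introthm}

We now give the precise statements. An \emph{immersed cobordism} is an oriented cobordism
whose only singularities are transverse double points in its interior. Isotopies are ambient
and fix the boundary. In a movie a double point appears as a crossing change. In \cite{CCKK}
a chain map $A$ is assigned to the change from a positive to a negative crossing, and a chain
map $B$ to the opposite change.

\begin{theorem}\label{thm-R3}
The maps $A$ and $B$ lift, uniquely up to homotopy, to maps of spectral tangle invariants.
These lifts extend the functor of \cite{LLS2} to immersed cobordisms $S$ between links in
$\RR^3$, or between tangles with an even number of endpoints. Up to homotopy and an overall
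sign, $\X(S)$ depends only on the isotopy class of $S$ and respects composition and gluing.
On homology it induces the map of \cite{CCKK}.
\end{theorem}

The proof in \cite{CCKK} rests on the fact that certain groups of maps are infinite cyclic.
For spectra one of these groups is $\ZZ\oplus\ZZ/2$, so an additional argument is needed.

\begin{theorem}\label{thm-S3}
Let $S,S'\subset\RR^3\times I$ be immersed link cobordisms which are isotopic in
$S^3\times I$. Then
\[ \X(S')=\pm\X(S)+\eta\cdot g \]
for some map $g$. Hence, if $E$ is a spectrum with $\eta\wedge 1_E=0$, then $E\wedge\X$ is a
functor, up to sign, on immersed cobordisms in $S^3\times I$.
\end{theorem}

This applies to the Khovanov spectrum with $2$ inverted, and to every complex oriented theory,
such as $KU$, $MU$ or Morava $K$-theory. The next theorem shows that the term $\eta\cdot g$
cannot be omitted.

\begin{theorem}\label{thm-fail}
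\begin{enumerate}
\item There is an embedded cobordism from the trefoil $K$ to itself which is isotopic to
$K\times I$ in $S^3\times I$, and which acts by $1$ on a sphere summand of $\X(K)$ and by
$-1\neq 1$ on a Moore spectrum summand.
\item Let $E$ be a ring spectrum with $\eta\notin 2\pi_1E$. Then $E\wedge\X$ is not invariant
under isotopy of embedded cobordisms in $S^3\times I$, even up to a sign which depends on the
quantum degree.
\end{enumerate}
\end{theorem}

Part (2) applies to $\Sph$, $KO$ and $tmf$. For a ring spectrum $E$ such that $\pi_1E$ has no
element of order four, the two theorems give an exact criterion: $E\wedge\X$ is functorial up
to sign in $S^3\times I$ if and only if $\eta=0$ in $\pi_1E$. We do not decide the remaining
case, in which $\eta$ is nonzero and divisible by $2$, and we do not remove the overall sign.
Earlier work, including the sources of our methods, is discussed in \S\ref{ssec-related}.

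{\bf Organization.}
\S\ref{sec-review} recalls the Khovanov spectra of tangles. \S\ref{sec-conn} constructs a
coherent way of sliding a dot along a strand. \S\ref{sec-ext} uses it to prove
Theorem~\ref{thm-R3}. \S\ref{sec-sweep} treats the sweep-around move and proves
Theorems~\ref{thm-S3} and~\ref{thm-fail}. The proof of Theorem~\ref{thm-fail}(1), in
\S\ref{ssec-trefoil}, can be read directly after \S\ref{sec-review}.

\section{Review of Khovanov spectra}\label{sec-review}

We work in stable $\infty$-categories and usually write $\ot$ for the smash product. Spectra
carry a quantum grading, called the \emph{degree}. The degree $j$ part of $M$ is $M_j$, the
notation $M\{k\}$ raises degrees by $k$, and $\Hom(M,N)$ is the graded mapping spectrum. A
\emph{shift} of $M$ is an object $\Sigma^iM\{k\}$. We follow the conventions of \cite{LLS2}:
the labels $1$ and $X$ of a circle have degrees $-1$ and $1$, so a dot has degree $2$. The
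bidegree $(t,q)$ of \cite{CCKK} becomes dimension $-t$ and degree $-q$.

We use the following results of \cite{LLS1} and \cite[\S\S 2, 4, Thms.~1, 4]{LLS2}.

\begin{enumerate}
\item[(K1)] For even $n$ there is a graded spectral category $H_n$ whose objects are the
crossingless matchings of $n$ points. The spectrum $H_n(a,b)$ is a wedge of $0$-spheres, one
for each labeling of the circles of $a\cup\bar b$ by $1$ and $X$. Let $\cC_n$ be the category
of graded $H_n$-modules. Thus $\cC_0$ consists of graded spectra, and $\cC_2$ of modules over
$V:=\Sph\vee\Sph\{2\}$.
\item[(K2)] Let $T$ be a tangle diagram in a disk with $k$ holes, having $n$ outer endpoints
and $m_i$ endpoints on the $i$th hole, all these numbers being even. It determines a
multi-module, and so a functor
$\X(T):\cC_{m_1}\times\dots\times\cC_{m_k}\to\cC_n$ which preserves colimits and shifts in
each variable. Insertion of diagrams into holes corresponds to composition of functors. Up to
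a shift, $\X(T)$ is the total cofiber of the cube of resolutions of $T$. Its singular chains
are Khovanov's complex.
\item[(K3)] An embedded cobordism induces a map which refines Khovanov's map. Up to homotopy
and an overall sign it is invariant under isotopy, and it respects composition and insertion.
A planar isotopy acts by the induced isomorphism of cubes.
\end{enumerate}

\begin{lemma}\label{lem-hur}
Let $T,T'$ be diagrams without holes and with the same $n$ endpoints. Then
$\Hom(\X(T),\X(T'))$ is a finite spectrum whose homology is the Khovanov homology of
$\bar T\cup T'$, shifted by $\{n/2\}$. If in some degree this homology is free and lies in a
single dimension $d$, then in that degree the mapping spectrum is a wedge of $d$-spheres and
$\pi_d=H_d$.
\end{lemma}

\begin{proof}
The module $\X(T)$ is built from finitely many shifts of representable modules. So the mapping
spectrum is finite, and its chain complex is the complex of maps between the two Khovanov
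complexes. The homology of the latter is given by \cite[Lemma 2.2]{CCKK}. Now apply the
Hurewicz theorem.
\end{proof}

\begin{example}\label{ex-trivial}
Call $T$ \emph{trivial} if it is obtained from a crossingless matching with $k$ arcs by
braiding the endpoints. Then $\End(\X(T))\simeq V^{\ot k}$, generated by one dot on each arc.
This spectrum vanishes in negative degrees and is $\Sph$ in degree zero. So an equivalence
between shifts of trivial tangles is unique up to sign. Both sides of a Reidemeister II or III
move are trivial.
\end{example}

\begin{example}\label{ex-crossing}
Number four endpoints cyclically, and let $X_i$ be the dot at the $i$th one. Let $a$ be the
matching $\{14,23\}$ and $b$ the matching $\{12,34\}$. The saddles $s:a\{1\}\to b$ and
$s':b\{1\}\to a$ generate their groups of homotopy classes, which are infinite cyclic. Up to
shift the two crossings are
\[ C:=\Cone(s),\qquad C':=\Cone(s'). \]
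With this normalization all Reidemeister II moves involve the same shift, and the
Reidemeister III moves involve none. By Lemma~\ref{lem-hur} the usual relations hold up to
homotopy: $s's$ and $ss'$ are the sums of the dots on the two arcs, and on a crossing
$X_3=-X_1$ and $X_4=-X_2$.

The homology of $\Hom(C,C')$, and of $\Hom(C',C)$, is that of the Hopf link. It consists of
four copies of $\ZZ$, in (dimension, degree)
\begin{equation}\label{eq-hopf}
(-1,-1),\quad(-1,1),\quad(1,3),\quad(1,5).
\end{equation}
\end{example}

\section{Dots and connections}\label{sec-conn}

\subsection{Linearity over the dots}
The ring $V$ is the suspension spectrum of the pointed commutative monoid $\{0,1,X\}$ with
$X^2=0$, so it is a graded $E_\infty$-ring. Since it lives in degrees $0$ and $2$, it is the
trivial square-zero extension of $\Sph$, and it has an automorphism $X\mapsto -X$. Let
$R:=\Sph[x]=\Sigma^\infty_+\mathbb{N}$, with $x$ in degree $2$. We obtain two $E_\infty$-maps
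$R\to V$, given by $x\mapsto\pm X$. An \emph{edge} of a diagram is a component of the
complement of its crossings.

\begin{prop}\label{prop-dots}
\begin{enumerate}
\item The dots at the endpoints enrich $H_n$ in $V^{\ot n}$-modules. Hence $\cC_n$ is a
$V^{\ot n}$-linear category.
\item If $T$ has $e$ edges, then $\X(T)$ is a multi-module in $V^{\ot e}$-modules. The action
at each inner or outer endpoint is identified with the action of its edge.
\item The equivalences for insertion in {\rm(K2)} are linear over these actions.
\end{enumerate}
\end{prop}

\begin{proof}
The categories, multi-modules and gluing maps all come from one procedure; see
\cite[\S\S 2.11, 3]{LLS1} and \cite[\S\S 2.3, 4.3]{LLS2}. A shape multicategory, which lists
the required operations, is mapped to embedded cobordisms. These are mapped to the Burnside
$2$-category of finite sets and correspondences, and then to spectra by $K$-theory, which is a
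symmetric multifunctor \cite{EM}. The set assigned to a cobordism with labeled boundary is a
product over its components, and its cardinality is the matrix entry of Khovanov's TQFT. The
bijection assigned to a gluing or an isotopy is a product over the components of the resulting
surface.

This assignment extends to cobordisms whose components carry dots. Every matrix entry of a
connected surface with at least one dot is $0$ or $1$. Accordingly we assign to such a
component the empty set or a point. After a gluing, an undotted component is made of undotted
pieces, and there we use the old bijection. On a dotted component there is exactly one
bijection. Coherence conditions can be checked one component at a time. Each is then either an
old condition or an equality of bijections between sets with at most one element.

Now enlarge the shape multicategory by one commutative algebra for each edge (in case (1), for
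each endpoint), and let the operations accept extra inputs from these algebras, symmetrically.
Send each algebra to the set $\{1,X\}$ with its partial multiplication. An input $X$ places a
dot on the component containing the given edge. This component is well defined, since the
saddles of the cube lie at the crossings, and the multiplication and gluing cobordisms connect
all copies of a given endpoint. By the previous paragraph the multifunctor to the Burnside
category extends to the larger shape. Its $K$-theory is the asserted structure.
\end{proof}

\subsection{Connections}
A \emph{marking} of $n$ endpoints is a choice of two of them, one incoming and one outgoing,
with a sign for each. The two signed dots $x_1,x_2$ make $\cC_n$ linear over $R\ot R$. We
regard $R$ as an algebra over $R\ot R$ by multiplication.

\begin{definition}
Let $\cC_n^\nabla$ be the category of $R$-modules in the $R\ot R$-linear category $\cC_n$, and
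let $u:\cC^\nabla_n\to\cC_n$ be the forgetful functor. A \emph{connection} on an object of
$\cC_n$ is a lift of it to $\cC_n^\nabla$. We write $\Hom^\nabla$ for maps in $\cC_n^\nabla$.
\end{definition}

Informally, a connection is a homotopy $x_1\simeq x_2$ together with all of its higher
coherences. The functor $u$ preserves colimits and detects equivalences. It has a left adjoint
$F=R\ot_{R\ot R}-$ and a right adjoint $G=\Hom_{R\ot R}(R,-)$. The objects $FY$ are called
\emph{free}, and they generate $\cC_n^\nabla$ under colimits. As an $R\ot R$-module, $R$ is
the cone of $x_1-x_2$. On homotopy groups one sees that its dual is the $R$-module
$\Sigma^{-1}R\{-2\}$. Therefore
\begin{equation}\label{eq-FG}
uFY\simeq\Cone(x_1-x_2:Y\{2\}\to Y),\qquad F\simeq\Sigma G\{2\}.
\end{equation}

Suppose that a diagram $T$ contains an oriented arc $U$ without crossings, which begins and
ends on the outer boundary and runs through $k$ distinct holes. Give a sign to each of its
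$k+1$ edges. This marks the outer boundary and these $k$ holes.

\begin{lemma}\label{lem-glue}
The functor $\X(T)$ lifts to one which takes objects with connection in the marked holes, and
ordinary objects in the other holes, to an object with connection. These lifts are compatible
with insertion. In each marked variable they commute with $F$:
\[ F\,\X(T)(uM_1,\dots,Y,\dots,uM_k)\xrightarrow{\ \sim\ }\X(T)(M_1,\dots,FY,\dots,M_k). \]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop-dots}, $\X(T)$ is linear over $R^{\ot(k+1)}$, with one factor for
each edge of $U$. A connection on the $i$th input makes the output a module over
$R^{\ot(k+1)}\ot_{R\ot R}R$, formed using the two edges at the $i$th hole. All $k$ connections
make it a module over the tensor product of these algebras over $R^{\ot(k+1)}$. This product
is $R\ot_R\dots\ot_RR=R$, so the output has a connection. Compatibility with insertion follows
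from Proposition~\ref{prop-dots}(3) and associativity of relative tensor products.

If we use all connections except the $i$th, the same argument identifies the actions before
the $i$th hole with $x_1$ and the actions after it with $x_2$. So the output is an
$R\ot R$-linear functor of the $i$th input. The lift is the induced functor on $R$-modules,
and this commutes with $F$.
\end{proof}

For $k=0$ the lemma gives a connection along any arc without crossings. We write $U$ also for
the single arc in $\cC_2^\nabla$ with this connection, so that $uU=V$.

\begin{prop}\label{prop-exist}
Mark the two ends of either strand of a crossing, with opposite signs. Then the crossing has a
connection.
\end{prop}

\begin{proof}
Say the crossing is $C$ and the marked ends are $1$ and $3$; the other cases are the same. Let
$\Lambda=V\ot V$ act at the ends $1$ and $2$. The unit $\Lambda\to\End(C)$ is an equivalence,
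by Example~\ref{ex-trivial}. The signed dot at $3$ makes $\End(C)$ an algebra over
$\Lambda\ot R$. By the universal property of the center \cite[\S 5.3.1]{Lu}, such a structure
on the unit $\Lambda$-algebra is the same as an $E_2$-map $\rho:R\to\Lambda$. The signed dot
at $1$ is an $E_\infty$-map $\rho_0:R\to\Lambda$. As $X_3=-X_1$, both maps send $x$ to the
same class $z=\pm X_1$. If $\rho\simeq\rho_0$ as $E_2$-maps, then $R\ot R$ acts on $\End(C)$
through the multiplication to $R$. Then $\rho_0$ is a map of $R\ot R$-algebras $R\to\End(C)$,
that is, a connection. So it is enough to show that the space of graded $E_2$-maps
$R\to\Lambda$ with $x\mapsto z$ on $\pi_0$ is connected.

Since $\Lambda$ vanishes above degree $4$, only the degrees $\le4$ of $R$ matter. In degrees
$0,2,4$ the free $E_2$-algebra on $x$ is $\Sph,\Sph,\Sigma^\infty_+\RR P^1$. In this range $R$
is obtained from it by attaching one $E_2$-cell along $\RR P^1$. Hence the space of $E_2$-maps
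is the fiber of a map
\[ Q:\Omega^\infty\Lambda_2\to\Omega^{\infty+1}\Lambda_4 . \]
Here $Q$ is the reduced part of the restriction to $\RR P^1\subset B\Sigma_2$ of the total
squaring operation $\mathcal P$. The components of the fiber lying over $z$ form the cokernel
of $Q_*:\pi_1(\Omega^\infty\Lambda_2,z)\to\pi_2\Lambda_4$. The target is $\ZZ/2$, generated by
$\eta^2X_1X_2$.

Take the loop $z+\delta$ with $\delta=\eta X_2$. The sum formula for power operations
\cite[Ch.~VIII, \S1]{BMMS} reads
\[ \mathcal P(z+\delta)=\mathcal P(z)+\mathcal P(\delta)+z\delta\cdot\mathrm{tr}(1). \]
The first term is constant along the loop. The second vanishes, because $\delta$ comes from a
single factor $V$ and $V_4=0$. The transfer of the connected double cover of $\RR P^1$ is
$2+\eta$. So $Q_*(z+\delta)=\eta z\delta=\eta^2X_1X_2$, and the cokernel is zero.
\end{proof}

\section{Extension of Khovanov spectra to double points}\label{sec-ext}

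\subsection{Maps of spectra associated with double points}
Orient the strands so that $a$ is the oriented resolution. Up to shift, $C$ is then the
positive crossing and $C'$ the negative one. In \cite[Def.~3.1]{CCKK} the chain maps
$A:C\to C'$ and $B:C'\to C$ each have a single component, from $b$ to $b$. It is
$\pm(X_1-X_4)$ for $A$ and the identity for $B$. They generate the summands $(1,3)$ and
$(-1,-1)$ of \eqref{eq-hopf}, by \cite[Prop.~3.2]{CCKK}. The four summands have distinct
degrees, so Lemma~\ref{lem-hur} applies to each.

\begin{definition}\label{def-AB}
To a double point we assign the unique lift of the corresponding chain map,
\[ A\in\pi_1\Hom(C,C')_3\cong\ZZ\qquad\text{or}\qquad B\in\pi_{-1}\Hom(C',C)_{-1}\cong\ZZ. \]
To the other elementary movies we assign the maps of (K3).
\end{definition}

We need a description of $A$ in terms of $B$. Let $\Lambda$ be a graded $E_\infty$-ring, let
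$D,W\in\pi_0\Lambda_2$, and consider a cofiber sequence in a $\Lambda$-linear category,
\begin{equation}\label{eq-tri}
Y\xrightarrow{\ i\ }J\xrightarrow{\ j\ }Y'\xrightarrow{\ \beta\ }\Sigma Y.
\end{equation}
Suppose we are given an object $c$, a null-homotopy $\nu$ of $D$ on $c$, and an equivalence
$J\simeq c\ot_\Lambda\Lambda/W$, where $\Lambda/W$ is the cone of $W$. Then $\nu\ot1$ is a
null-homotopy of $D$ on $J$, and hence of $i\circ D$. It determines a lift of $D$ along
$\beta$,
\[ \alpha:\Sigma Y\{2\}\to Y',\qquad \beta\alpha=D. \]

\begin{lemma}\label{lem-A}
The map $A$ arises in this way, up to sign, from $\beta=B$, $c=a$, $\Lambda=R^{\ot4}$ acting by
the four dots, $W=X_1+X_2$ and $D=X_1-X_4$.
\end{lemma}

\begin{proof}
The octahedral axiom gives a cofiber sequence
$C\{1\}\to\Cone(s's)\to C'\to\Sigma C\{1\}$. Its last map is the composite
$C'\to\Sigma b\{1\}\to\Sigma C\{1\}$, which is $\pm B$. On $a$ we have $s's=W$ and $D=0$, so
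the construction applies. It yields a multiple of $A$. On homology $BA=\pm D$, and $D$ has
infinite order in $\pi_0\End(C)$. So the multiple is $\pm A$.
\end{proof}

\begin{lemma}\label{lem-indep}
Suppose that $\End(c)$ vanishes in negative degrees and is $\Sph$ in degree zero, that
$\pi_1\Lambda_2\to\pi_1\End(c)_2$ is onto, and that $W$ has infinite order in
$\pi_0\End(c)$. Then $\alpha$ does not depend on $\nu$ or on the equivalence
$J\simeq c\ot_\Lambda\Lambda/W$.
\end{lemma}

\begin{proof}
Two choices of $\nu$ differ by the action of some $\lambda\in\pi_1\Lambda_2$. The resulting
null-homotopies on $J$ differ by $\lambda\cdot1_J$, so the lifts differ by
$\pm\lambda\cdot ji=0$.

Two equivalences differ by a degree zero automorphism $g$ of $J=c\ot_\Lambda\Lambda/W$. Since
$\Hom(c,J)_0=\Sph$, there is an integer $m$ such that $g-m$ vanishes on $c$. Thus $g-m$
factors through a map $\Sigma c\{2\}\to J$. In the exact sequence
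\[ \pi_1\End(c)_2\to\pi_1\Hom(c,J)_2\to\pi_0\End(c)_0\xrightarrow{\ W\ }\pi_0\End(c)_2 \]
the last map is injective. So $g-m$ is a composite
$J\to\Sigma c\{2\}\xrightarrow{\lambda}c\to J$ with $\lambda\in\pi_1\Lambda_2$. This shows
that $g=1_c\ot g_0$ for an endomorphism $g_0$ of $\Lambda/W$. The null-homotopy $\nu\ot1$ is
natural in the second tensor factor, so $g$ preserves it.
\end{proof}

\subsection{Related work}\label{ssec-related}
\begin{enumerate}
\item The maps $A,B$, the movie moves for immersed surfaces, and the method of checking them
by means of the Hopf link are from \cite{CCKK}. The use of small tangles to pass from homology
to homotopy is from \cite{LLS2}.

\item H.~Imori, T.~Sano, K.~Sato and M.~Taniguchi \cite{ISST} defined maps on Khovanov
homology for double points labeled by arbitrary classes of the Hopf link. They proved isotopy
invariance for homogeneous labels, and fixed the sign for one choice of labels. Singular foams
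in $S^3\times I$ are treated in \cite[Appendix A]{RSWWZ} by means of the sweep-around move.
By Theorem~\ref{thm-fail} that move is not available for spectra.

\item Connections are a spectral version of the dot-sliding homotopies which underlie the
deformation of J.~Batson and C.~Seed \cite{BS} and the $y$-ifications of \cite{GH,Sa}. In the
Batson--Seed theory crossing changes become invertible. O.~Gujral and A.~Levine used this to
show that Khovanov homology does not see the linking of cobordisms between split links
\cite{GL}. Our proof of Theorem~\ref{thm-S3} follows their strategy. The new feature is that,
for spectra, inverting crossing changes can lose multiples of $\eta$.

\item Localization in Borel cohomology was applied to Khovanov spectra of periodic links in
\cite{BPS,SZ}. We use it in \S\ref{ssec-trefoil}.

\item J.~Migdail and S.~Wehrli showed that odd Khovanov homology violates the sweep-around
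move; see \cite{MW}. The lasagna homotopy type proposed in \cite[\S3]{KNO} takes as an input
that isotopic cobordisms between links in $S^3$ induce equal maps of Khovanov spectra. By
Theorem~\ref{thm-fail}, this does not hold for isotopies in $S^3\times I$.
\end{enumerate}

\subsection{Checking the movie moves}
By \cite[Thm.~4.1]{CCKK}, movies of isotopic immersed cobordisms are related by the moves for
embedded surfaces together with the following ones. In MM16 a double point passes from one
crossing of a Reidemeister II move to the other. In MM17 it passes through a Reidemeister III
move, in which the third strand lies over both, or under both, of the strands at the double
point. In MM18 it passes over a fold. The remaining moves exchange a double point with a
distant event.

\begin{proof}[Proof of Theorem~\ref{thm-R3}]
Only isotopy invariance remains to be proved, and by (K2) each move can be checked in the disk
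where it occurs. The embedded moves hold by (K3). Distant events commute up to sign, since
they take place in different variables of a functor $\X(T)$.

{\bf MM16 and MM18.} Each side is obtained from $A$ or $B$ by applying an equivalence of
categories (adding a crossing, or a planar isotopy) and composing with equivalences. So the
two sides generate the same infinite cyclic group, and they agree up to sign.

{\bf MM17 for $B$.} Cut out a hole around the crossing which changes. The two sides of the
Reidemeister III move become functors $P,P':\cC_4\to\cC_6$. In $P$ the third strand crosses
two of the four strands which leave the hole, and in $P'$ it crosses the other two. Each
functor adds a disjoint arc and then applies a braid, so it tensors mapping spectra with $V$.
By \eqref{eq-hopf}, the spectrum $\Hom(C',C)\ot V$ is a single sphere in degree $-1$. So the
Reidemeister III equivalences carry the generator $P(B)$ to $\pm P'(B)$.

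{\bf MM17 for $A$.} In degree $3$ the spectrum $\Hom(C,C')\ot V$ is $\Sph^1\vee\Sph^{-1}$,
whose $\pi_1$ is $\ZZ\oplus\ZZ/2$. To exclude a discrepancy in the second summand we use
Lemmas~\ref{lem-A} and~\ref{lem-indep}.

Let $\Lambda=V^{\ot6}$. By Proposition~\ref{prop-exist}, each of the two crossings of $P$ has
a connection along the strand which leads to the hole. As in the proof of
Lemma~\ref{lem-glue}, these connections make $P$ linear along an $E_\infty$-map
$R^{\ot4}\to\Lambda$. This map sends the $i$th generator to $-X_i$ if the $i$th strand is
crossed, and to $X_i$ otherwise. The same holds for $P'$, with all four signs reversed. So the
images of $D$ and $W$ in $\pi_0\Lambda$ for $P'$ are the negatives of those for $P$.

Linear exact functors preserve the construction of $\alpha$. By Lemma~\ref{lem-A}, $\pm P(A)$
is therefore the map $\alpha$ built from $\beta=P(B)$ and $c=P(a)$, and similarly for $P'$. By
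the case of $B$, the Reidemeister III equivalences extend, after adjusting a sign, to an
equivalence of the two cofiber sequences \eqref{eq-tri}. Also $P(a)\simeq P'(a)$, by a planar
isotopy or two Reidemeister II moves. This object is a trivial tangle, and the two dots in $W$
lie on different arcs of it. By Example~\ref{ex-trivial} it satisfies the hypotheses of
Lemma~\ref{lem-indep}. Negating $W$ does not change $\Lambda/W$, and negating $D$ negates
$\alpha$. Hence $P(A)$ is carried to $\pm P'(A)$.
\end{proof}

\begin{remark}
The proof does not use orientations. Rotating $A$ and $B$ by a quarter turn gives crossing
change maps in the opposite directions, and these satisfy the same moves. Dots slide along the
surface up to sign. So Theorems~\ref{thm-R3} and~\ref{thm-S3} hold when each double point is
labeled by any of the four generators \eqref{eq-hopf}. This lifts the homogeneous maps of
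\cite{ISST} on undeformed Khovanov homology.
\end{remark}

\section{The sweep-around move for immersed surface cobordisms}\label{sec-sweep}

Let $L$ be a link diagram and let $U$ be a long horizontal arc below it in the plane. Move $U$
upward across $L$ as an overpass, and bring it back as an underpass. This movie induces an
automorphism $\phi_L$ of $V\ot\X(L)$ in $\cC_2$. By (K3), different diagrams of one link give
automorphisms which are conjugate up to sign. The main result of this section is the
following.

\begin{theorem}\label{thm-phi}
For every $L$ there is a class $f_L\in\pi_{-1}\End(\X(L))_{-2}$ such that
\[ \phi_L=\pm(1+X\ot\eta f_L). \]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-S3}, assuming Theorem~\ref{thm-phi}]
As in \cite{MWW}, a generic isotopy in $S^3\times I$ meets the arc $\{\infty\}\times I$
finitely many times. It does so away from the double points. At each such moment the surface
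changes by a tube sum with a small sphere linking the arc. In $\RR^3\times I$ this is a large
sphere in a slice $\RR^3\times\{t\}$, which encloses the link $L$ in that slice.

So the movie changes by the insertion or deletion of the following sweep-around. A circle is
born next to $L$, an arc of it performs the motion $\phi_L^{\pm1}$, and the circle merges with
$L$ at a point $p$. Note that $\phi_L^{-1}=\phi_L$, because $X^2=0$ and $2\eta=0$. The
inserted movie therefore induces
\begin{equation}\label{eq-sweep}
\pm(1+\eta X_pf_L):\X(L)\to\X(L),
\end{equation}
where $X_p$ is the dot at $p$. Between these moments Theorem~\ref{thm-R3} applies. Multiples
of $\eta$ form a two-sided ideal, and the theorem follows.
\end{proof}

To prove Theorem~\ref{thm-phi} we lift both halves of the movie to objects with a connection
along $U$. The two lifts will agree modulo free objects.

\subsection{Connections modulo free objects}
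Let $\cC_n^t$ be the Verdier quotient of $\cC_n^\nabla$ by the thick subcategory generated by
the free objects, and write $\Hom^t$ for its mapping spectra. By Lemma~\ref{lem-glue},
insertion descends to these quotients in each marked variable.

\begin{lemma}\label{lem-tate}
\begin{enumerate}
\item Every $N\in\cC_n^\nabla$ is isomorphic in $\cC_n^t$ to objects $N^{(\pm1)}$ with
$uN^{(\pm1)}\simeq\Sigma^{\pm2}uN\{\pm2\}$.
\item If $\Hom(uM,uN)$ vanishes in negative degrees, then
$\Hom^\nabla(M,N)_0\to\Hom^t(M,N)_0$ is an equivalence.
\item Let $Y$ be a finite graded spectrum, and let $g\in\pi_0\End^\nabla(U\ot Y)_0$ vanish in
$\cC_2^t$. Then $ug=X\ot\eta f$ for some $f\in\pi_{-1}\End(Y)_{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $N^{(1)}$ be the cofiber of the counit $FuN\to N$, and $N^{(-1)}$ the fiber of the
unit $N\to GuN$. Both maps split after applying $u$, so \eqref{eq-FG} gives the claim.

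(2) Iteration gives a sequence $N=N^{(0)}\to N^{(1)}\to N^{(2)}\to\cdots$. Its maps have free
fibers and become null after applying $u$. So $\operatorname{colim}_k\Hom^\nabla(-,N^{(k)})$
vanishes on free objects, and on the thick subcategory they generate. It follows that
\[ \Hom^t(M,N)\simeq\operatorname{colim}_k\Hom^\nabla(M,N^{(k)}). \]
By \eqref{eq-FG}, the fiber of the $k$th map of this system is
\begin{equation}\label{eq-layer}
\Hom^\nabla(M,FuN^{(k)})\simeq\Sigma^{2k+1}\Hom(uM,uN)\{2k+2\},\qquad k\ge0.
\end{equation}
Under the hypothesis of (2) these fibers vanish in degree zero.

(3) Let $J_k$ be the fiber of $U\to U^{(k)}$. For some $k\geq1$ the map $g$ factors through
$J_k\ot Y$. Since $Y$ is finite, $ug$ lies in the image of $\theta\ot\End(Y)$, where $\theta$
is the map of graded spectra
\[ \theta:\Hom^\nabla(U,J_k)\to\End^\nabla(U)\to\End(uU)=V. \]
By \eqref{eq-layer}, the source of $\theta$ is filtered with quotients
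$\Sigma^{2i+1}V\{2i+2\}$ for $0\le i<k$. So it vanishes below degree $2$ and is $\Sph^1$ in
degree $2$. The target vanishes above degree $2$. Thus the only possible component of $\theta$
is a map $\Sph^1\to\Sph\cdot X$, and this is $0$ or $\eta$.
\end{proof}

\subsection{Passing over the link}
Orient $U$ from left to right and give its edges alternating signs, beginning with $+$. A
crossing on $U$ has \emph{type} $1$ if the signs before and after it are $(+,-)$, and type $2$
if they are $(-,+)$.

Choose the diagram $L$ in Morse position for the height function. After rotating some
crossings, we may assume that each one is the cone of the saddle from two vertical arcs to two
horizontal arcs. The arc $U$ passes the minima and maxima of $L$ by Reidemeister II moves, and
the crossings by Reidemeister III moves. We call these the \emph{elementary moves}. Each side
of an elementary move has either no crossings on $U$, or one crossing of each type.

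Let $\iota:\cC^\nabla_n\to\cC^\nabla_{n+2}$ add a small arc with unmarked ends, and let
$\kappa:\cC^\nabla_{n+2}\to\cC^\nabla_n$ join these two ends. Then $\kappa\iota$ adds a
disjoint circle, and capping it off gives a natural map $\kappa\iota M\to M$.

\begin{lemma}\label{lem-adj}
The resulting map $\Hom^\nabla(N,\iota M)\to\Hom^\nabla(\kappa N,M)$, written
$h\mapsto h^\flat$, is an equivalence up to a shift of degree. The same holds without
connections.
\end{lemma}

\begin{proof}
First omit the connections. If $M,N$ are crossingless matchings, both sides are wedges of
spheres indexed by labelings of the same circles, and the map is the evident isomorphism on
homology. The claim extends to all $M$ because $N$ and $\kappa N$ are compact, and then to all
$N$ by colimits. With connections, the case of free $N$ reduces to this one, since $\kappa$
commutes with $F$. The general case follows by colimits.
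\end{proof}

\begin{prop}\label{prop-over}
There are connections $O_1,O_2$, of types $1$ and $2$, on shifts of the crossing with $U$ on
top, such that each elementary move lifts to an equivalence of objects with connection.
\end{prop}

\begin{proof}
Choose $O_1$ by Proposition~\ref{prop-exist}; we construct $O_2$ below. Let $Y_{12}=O_1O_2$
and $Y_{21}=O_2O_1$ denote two crossings placed consecutively along $U$. Each has two lower
and two upper unmarked ends. Let $\kappa_\dn,\kappa_\up$ join the lower or the upper ends, and
let $\iota_\dn,\iota_\up$ add an arc below or above $U$. By Example~\ref{ex-trivial}, any
equivalence between the two sides of a move lifts the Reidemeister map up to sign. So for the
Reidemeister II moves we need
\begin{equation}\label{eq-R2}
\kappa_\dn Y\simeq\iota_\up U\quad\text{and}\quad\kappa_\up Y\simeq\iota_\dn U,
\qquad Y\in\{Y_{12},Y_{21}\}.
\end{equation}

\emph{Step 1.} Let $M\in\cC_4^\nabla$ have incoming sign $-$, and suppose that the next end
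counterclockwise from the incoming one is unmarked. Let $O_1*M$ be obtained by joining these
two ends to the outgoing and the lower end of $O_1$. The underlying functor adds a crossing,
so it is an equivalence. The functor $O_1*-$ commutes with $u$, with $F$ and with colimits.
Hence it induces equivalences on maps out of free objects, and then on all maps. Its image
contains the free objects. So it is an equivalence.

Define $O_2$ by $O_1*O_2\simeq\iota_\up U$, that is, $\kappa_\dn Y_{12}\simeq\iota_\up U$. By
the ordinary Reidemeister II move, $uO_2$ is a shift of the required crossing. By
Example~\ref{ex-crossing}, with this shift no elementary move involves a further shift.

\emph{Step 2.} In $O_1O_2O_1$, join the lower ends of the first two crossings and the upper
ends of the last two. The result is $O_1*\kappa_\up Y_{21}$. Applying Step 1 to the first two
crossings shows that it is equivalent to $O_1\simeq O_1*\iota_\dn U$. Since $O_1*-$ is an
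equivalence, $\kappa_\up Y_{21}\simeq\iota_\dn U$.

\emph{Step 3.} For a given $Y$, each equivalence in \eqref{eq-R2} implies the other. Suppose
for instance that the first holds. Then, up to shift,
\begin{equation}\label{eq-split}
\kappa_\dn\kappa_\up Y\simeq\kappa_\up\iota_\up U\simeq U\oplus U\{2\}.
\end{equation}
The Reidemeister map $u\kappa_\up Y\to u\iota_\dn U$ generates the lowest degree of its
mapping spectrum. By Lemma~\ref{lem-adj} it corresponds to a generator of lowest degree of
$\Hom(V\oplus V\{2\},V)$, which up to sign is the second projection. This projection lifts to
$\cC_2^\nabla$, so the Reidemeister map lifts as well. The lift is an equivalence because $u$
detects equivalences. This proves \eqref{eq-R2}.

\emph{Step 4.} Consider a Reidemeister III move. Its two sides are obtained by attaching a
crossing of $L$ below or above $Y$. Resolve this crossing. By \eqref{eq-R2}, the two sides are
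the cones of two maps
\[ s_1,s_2:Y\{1\}\to Z:=\iota_\dn\iota_\up U\qquad\text{in }\cC_6^\nabla. \]
Attaching $uY$ adds an arc and applies a braid, so $\Hom(uY,uZ)\simeq\Hom(a,b)\ot V$. For
either $i$, the maps $us_i$ and $X\cdot us_i$ form a basis of this $V$-module, where $X$ is
the dot at an end of the upper arc of $Z$. Together with \eqref{eq-split}, this shows that
$s_1^\flat$ and $(Xs_1)^\flat$ are the components of an equivalence from
$\kappa_\dn\kappa_\up Y$ to a sum of two shifts of $U$. Therefore
$s_2^\flat=c_0s_1^\flat+c_1(Xs_1)^\flat$, for endomorphisms $c_0,c_1$ of $U$ of degrees $0$
and $-2$. Equivalently,
\[ s_2=g\,s_1,\qquad g:=\iota_\dn\iota_\up(c_0)+\iota_\dn\iota_\up(c_1)X. \]
Here $uc_1=0$ for degree reasons, and $uc_0=\pm1$ because $us_2$ is a generator. So $g$ is an
equivalence, and $\Cone(s_1)\simeq\Cone(s_2)$.
\end{proof}

\subsection{Passing under the link}

\begin{prop}\label{prop-under}
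There are connections $N_1,N_2$ on shifts of the crossing with $U$ underneath, and
isomorphisms $O_i\cong N_i$ in $\cC_4^t$, with the following property. Each elementary move
with $U$ underneath has a lift to an equivalence of objects with connection, and these
isomorphisms identify it in $\cC^t$ with the lift of Proposition~\ref{prop-over}.
\end{prop}

\begin{proof}
Suppress the shift of $O_i$ and write $uO_i=C=\Cone(s)$. The inclusion $b\to C$ is adjoint to
a map $Fb\to O_i$. Let $N_i'$ be its cofiber, so that $O_i\cong N_i'$ in $\cC^t_4$. The marked
ends have opposite signs and lie on different arcs of $b$, so $x_1-x_2=\pm ss'$ on $b$. The
underlying map
\[ \Cone(x_1-x_2:b\{2\}\to b)\to\Cone(s:a\{1\}\to b) \]
is the identity on $b$. It therefore comes from a map $r:b\{2\}\to a\{1\}$ with $sr=\pm ss'$.
By Example~\ref{ex-crossing}, $r=\pm s'$. The octahedral axiom gives
$uN_i'\simeq\Sigma C'\{1\}$.

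Put $N_1=N_1'$ and $N_2=(N_2')^{(-1)}$, using Lemma~\ref{lem-tate}(1). Relative to $O_1$ and
$O_2$, these carry the opposite shifts $\Sigma\{1\}$ and $\Sigma^{-1}\{-1\}$. So the extra
shifts cancel on each side of an elementary move.

Let $M,M'$ be the two sides of such a move, built from $N_1$ and $N_2$. Then $uM$ and $uM'$
are equivalent trivial tangles, with no shift, so all mapping spectra between them vanish in
negative degrees. Proposition~\ref{prop-over} and the isomorphisms $O_i\cong N_i$ give an
isomorphism $M\cong M'$ in $\cC^t$. By Lemma~\ref{lem-tate}(2), it and its inverse lift to
mutually inverse maps in $\cC^\nabla$. By Example~\ref{ex-trivial}, the underlying equivalence
is the Reidemeister map up to sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-phi}]
Let $T_0,\dots,T_r$ be the successive projections as $U$ moves across $L$. Filling the
crossings on $U$ with $O_1,O_2$, or with $N_1,N_2$, gives objects $O(T_k)$ and $N(T_k)$ of
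$\cC_2^\nabla$. The isomorphisms $O_i\cong N_i$ give isomorphisms $c_k:O(T_k)\to N(T_k)$ in
$\cC_2^t$. The lifted elementary moves give equivalences
\[ o_k:O(T_k)\to O(T_{k+1}),\qquad n_k:N(T_k)\to N(T_{k+1}). \]
We have $n_kc_k=c_{k+1}o_k$ in $\cC_2^t$. For the crossings inside the disk of the move this
is Proposition~\ref{prop-under}. For the others it holds because maps in different holes
commute.

In $T_0$ and $T_r$ the arc $U$ has no crossings. There both objects are $U\ot\X(L)$, and $c_0$
and $c_r$ are identity maps. So $(n_{r-1}\cdots n_0)^{-1}(o_{r-1}\cdots o_0)$ is an
automorphism of $U\ot\X(L)$ which becomes the identity in $\cC^t_2$. Its underlying map is
$\pm\phi_L$. Now apply Lemma~\ref{lem-tate}(3).
\end{proof}

\subsection{The trefoil}\label{ssec-trefoil}
Let $K$ be the closure of the $3$-braid $(\sigma_1^{-1}\sigma_2^{-1})^2$, drawn so that it is
preserved by the half turn about the braid axis. Let $S\subset\RR^3\times I$ be the trace of
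this half turn.

\begin{lemma}\label{lem-trivial}
The cobordism $S$ is isotopic to $K\times I$ in $S^3\times I$.
\end{lemma}

\begin{proof}
Up to a reflection, $K$ is the curve
$(e^{3i\theta},e^{2i\theta})/\sqrt2$ in $S^3\subset\mathbb{C}^2$, and the half turn is the
path $\mathrm{diag}(e^{it},1)$, $0\le t\le\pi$, in $SO(4)$. The path
$\mathrm{diag}(e^{3it},e^{2it})$ has the same endpoints. It preserves $K$, so its trace is
$K\times I$. The two paths differ by the loop $\mathrm{diag}(e^{2it},e^{2it})$, which makes
one full turn in each of two planes. This loop is trivial in $\pi_1SO(4)=\ZZ/2$. A homotopy
between the paths gives the isotopy.
\end{proof}

The Khovanov homology of the trefoil \cite{Kh1} shows that
\[ \X(K)_1\simeq\X(K)_3\simeq\Sph,\quad \X(K)_5\simeq\Sph^2,\quad
   \X(K)_7\simeq M:=\Sph^2\cup_2e^3,\quad \X(K)_9\simeq\Sph^3, \]
and that the other degrees vanish. Recall that $[M,M]\cong\ZZ/4$. The cobordism $S$ is a
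planar isotopy, so the map $\tau=\X(S)$ is induced by the symmetry of the cube of resolutions.
This symmetry generates an action of the group $C_2$ of order two.

\begin{prop}\label{prop-tau}
The map $\tau$ is $1$ on $\X(K)_1$ and $-1$ on $M$.
\end{prop}

\begin{proof}
Number the crossings $1,\dots,4$ along the braid. Index the vertices of the cube by the set
$I$ of crossings which have the unoriented resolution. Then $I=\emptyset$ is the terminal
vertex. A labeling of the circles at the vertex $I$ contributes a cell $\RR^I$, in degree
$4+|I|+\#X-\#1$. The symmetry exchanges $1$ with $3$ and $2$ with $4$, and permutes the
coordinates of the cells accordingly.

In degree $1$ the only cell is the labeling $111$ at $I=\emptyset$. So $\tau=1$ there.

The invariant vertices are $\emptyset$, $\{1,3\}$, $\{2,4\}$ and $\{1,2,3,4\}$. The first has
three invariant circles and the last has one circle. Each of the other two has one invariant
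circle and two small circles which are exchanged. Let $\varrho$ be the regular real
representation of $C_2$. In degree $7$ there are exactly four invariant cells:
\begin{itemize}
\item at $\emptyset$, the labeling $XXX$, a $0$-cell;
\item at each of $\{1,3\}$ and $\{2,4\}$, the labeling by $X$ on the small circles and $1$ on
the invariant circle, a cell of type $\varrho$;
\item at $\{1,2,3,4\}$, the labeling $1$, a cell of type $2\varrho$.
\end{itemize}
Both edges leaving $\{1,3\}$ merge the two small circles, and the same holds for $\{2,4\}$.
Since $X^2=0$, the correspondences leaving the two cells of type $\varrho$ are empty. So the
first three cells span an invariant subcomplex
\[ W=\Sph\vee\Sph^\varrho\vee\Sph^\varrho\subset M. \]
The quotient $M/W$ consists of free cells and one invariant cell.

Let $H$ denote Borel cohomology with coefficients in $\FF_2$, a module over $\FF_2[t]$. The
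generator of $H^2(M;\FF_2)$ is a class of lowest dimension, so it extends to $v\in H(M)$.
Then $Sq^1v$ extends the generator of $H^3(M;\FF_2)$. By the Leray--Hirsch theorem $H(M)$ is
free on $v$ and $Sq^1v$. The module $H(W)$ is free of rank three, and $H(M/W)$ has rank one.
By the long exact sequence, the image of $H(M)\to H(W)$ has rank at least two. So this map is
injective.

In dimension two $H(W)$ is spanned by $t^2$ and the Thom classes $\theta_1,\theta_2$ of
$\varrho$. They satisfy
\[ Sq^1t^2=0,\quad Sq^2t^2=t^4,\quad Sq^1\theta_i=t\theta_i,\quad Sq^2\theta_i=0. \]
The operator $Sq^2+t\,Sq^1+t^2$ annihilates all three classes. By injectivity,
\[ Sq^2v=t\,Sq^1v+t^2v. \]
Restrict the Borel construction to $\RR P^1\subset BC_2$. The result is the mapping torus of
$\tau$, that is, the cone of $1-\tau:M\to M$. Its cohomology is free over $\FF_2[t]/(t^2)$ on
$v$ and $Sq^1v$, and there $Sq^2v=t\,Sq^1v\ne0$. If $\tau$ were $1$ on $M$, the cone would be
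$M\vee\Sigma M$, on which $Sq^2$ vanishes. So $\tau$ is the other unit of $\ZZ/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fail}]
Part (1) is Lemma~\ref{lem-trivial} together with Proposition~\ref{prop-tau}.

For (2), note that every slice of every surface in the isotopy of Lemma~\ref{lem-trivial} is a
trefoil. So the proof of Theorem~\ref{thm-S3} expresses $\pm\tau$ as a product of conjugates
of maps $1+\eta X_pf_K$, as in \eqref{eq-sweep}. Each of these is the identity on $\X(K)_1$,
because $f_K$ lowers the degree. By Proposition~\ref{prop-tau} one of them is not the identity
on $M$. Hence
\[ \eta f_K:M\to\X(K)_5=\Sph^2 \]
is nonzero. The group $[M,\Sph^2]\cong\ZZ/2$ is generated by the composite
$M\to\Sph^3\xrightarrow{\eta}\Sph^2$, so $\eta f_K$ is this map. Its image in $E^2(M)$ is the
class of $\eta$ in the subgroup $\pi_1E/2\pi_1E$, which is nonzero by hypothesis.

Close the arc $U$ to a round circle $O$. Then $\phi_K$ is induced by a cobordism from
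$K\sqcup O$ to itself, in which an arc of $O$ sweeps out a sphere around $K$. In $S^3$ this
sphere also bounds a ball which contains $O$ and misses $K$. So in $S^3\times I$ the cobordism
is isotopic to the trace of a full turn of $O$ about a diameter. This turn is a contractible
loop of oriented circles, so its trace is isotopic to the product. On the other hand, on
$\X(K\sqcup O)_6\simeq M\vee\Sph^2$ the map $\phi_K$ has off-diagonal entry $\eta f_K$. This
entry remains nonzero after smashing with $E$. So $E\wedge\phi_K\neq\pm1$ in degree $6$.
\end{proof}

\end{document}
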